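\documentclass[11pt,letterpaper]{amsart}
\usepackage{enumitem}
\usepackage{mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\XX}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\tb}{\mathbf t}
\newcommand{\nb}{\mathbf n}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Langmuir instability of water waves]{Langmuir instability of large-amplitude steady gravity water waves with general vorticity}
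\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{76B15 (primary), 35B35, 35Q31, 35R35, 76B47, 76E30}

\begin{abstract}
We study three-dimensional perturbations of two-dimensional steady periodic gravity waves with general vorticity on water of finite depth. If the vorticity at the surface has the sign of a wind-driven current, the waves are unstable to longitudinal rolls, however large their amplitude. Symmetric waves without stagnation points have infinitely many unstable eigenvalues at every spanwise wavenumber. Without these two assumptions there is still an interval of unstable spectrum. Small waves are unstable on every non-uniform current without critical layers, whatever the sign of its vorticity. Under the Taylor sign condition, each of the eigenvalues produces nonlinear instability in the energy norm. This proves the Craik--Leibovich instability for the exact free-boundary Euler equations and applies along the whole global continuum of downstream waves.
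\end{abstract}

\maketitle

\section{Introduction}
Steady gravity waves with vorticity are by now known to exist in great abundance. Constantin and Strauss \cite{CS04} constructed global continua of unidirectional waves. Constantin, Strauss and V\u{a}rv\u{a}ruc\u{a} \cite{CSV16} admitted critical layers and overhanging profiles for constant vorticity, and Wahl\'en and Weber \cite{WW} did so for general vorticity. That overhanging waves really occur is shown in \cite{CH,DPMW,HW}. The present paper asks whether the waves on these continua persist when they are perturbed.

Rigorous instability results for periodic waves mostly concern small amplitudes. For irrotational flow there are proofs of the Benjamin--Feir instability \cite{BMV,BM,NS}, of its nonlinear version \cite{ChS}, and of transverse instability \cite{CNS}. Hur and Lin \cite{HL} showed that small waves inherit the instability of an unstable shear flow, and constant vorticity is treated by Hsiao, Hur and Yang \cite{HHY}. Formal stability with respect to two-dimensional perturbations is studied in \cite{CS07}.

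In oceanography, waves on a sheared current are associated above all with a different instability. It produces the rolls aligned with the wind that were described by Langmuir \cite{Langmuir}. Its standard explanation rests on the averaged equations of Craik and Leibovich \cite{CL}: rolls grow where the current and the Stokes drift increase with height together \cite{Craik77,Leibovich}. Craik \cite{Craik82} and Phillips and Shen \cite{PS} extended the theory to strong currents, on which the rolls also distort the wave. These works use formal expansions in the wave amplitude. We are not aware of an earlier proof that this instability is present in the free-boundary Euler equations, even for small waves.

Here we give such a proof, without averaging and without any restriction on the amplitude. To each closed streamline we attach a number $\Lambda$, which is an exact version of the product of the two shears above. Bernoulli's law fixes its sign at the surface. We then write the eigenvalue problem, for real growth rates $\sigma>0$, as a self-adjoint family of the form ``reflection plus compact''. If $\Lambda$ is positive somewhere, the relative Morse index of this family tends to infinity as $\sigma\to0$, which forces infinitely many eigenvalues.

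Several ingredients are borrowed. The displacement variables are those of Andrews and McIntyre \cite{AM}. Finding real eigenvalues by following an index in $\sigma$ is in the spirit of Lin \cite{Lin}. For waves with stagnation points we use the short-wave method of \cite{FV,LH}. It was developed for centrifugal instabilities by Bayly \cite{Bayly} and applied to Gerstner's explicit wave by Leblanc \cite{Leblanc}. The nonlinear argument combines Grenier's approximate solutions \cite{Grenier} with a relative energy similar to the distance functional in \cite{IPTT}.

Section \ref{sec:prelim} sets up the problem and introduces $\Lambda$, and Section \ref{sec:reform} justifies the reformulation. Sections \ref{sec:large} and \ref{sec:small} treat waves of large and of small amplitude. Section \ref{sec:nonlinear} proves nonlinear instability and applies the results to the downstream waves of \cite{WW}. An abstract counting lemma is proved in Appendix \ref{appx}.

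The following is an informal summary of Theorems \ref{thm:weyl}, \ref{thm:short}, \ref{thm:small} and \ref{thm:nonlinear}. The water is taken to pass along the surface from left to right in the frame of the wave. Then $\gamma(0)>0$ means that the current in the direction of propagation increases towards the surface, as it does under a following wind.

\begin{theorem*}
Consider steady periodic gravity waves with a smooth vorticity function $\gamma$ and no stagnation point on the surface.
\begin{itemize}[leftmargin=*]
\item Let $\gamma(0)>0$, and let the surface be non-flat with tangent angle in $[-\pi,\pi]$. Then the linearized three-dimensional problem has an interval of positive spectrum. Critical layers and overhanging profiles are allowed.
\item If such a wave is symmetric and has no stagnation points, then it has infinitely many positive eigenvalues at every spanwise wavenumber.
\item On every non-uniform current without critical layers, all sufficiently small bifurcating waves have a positive eigenvalue which is at least proportional to their amplitude.
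\item Under the Taylor sign condition, each of these eigenvalues makes the wave nonlinearly unstable.
\end{itemize}
In particular, if $\gamma\ge0$ and $\gamma(0)>0$, then every non-flat wave on the global downstream continuum of \cite{WW} is nonlinearly unstable.
\end{theorem*}

The condition on the tangent angle holds for all graphs and for all profiles that are monotone from crest to trough. We leave open the case of large waves with $\Lambda\le0$ throughout, and nonlinear instability in the presence of stagnation points.

\section{Statement of the problem and preliminaries}\label{sec:prelim}
\subsubsection*{Some notation}
The coordinates are $(X,Y,Z)$, with unit vectors $e_1,e_2,e_3$. The wave travels along the $X$-axis, $Y$ is vertical, and $Z$ is spanwise. We identify $X$ modulo the period $L$. For a vector field $\xi$ we write $\xi_\parallel=(\xi_1,\xi_2)$ and $(\nabla\xi)_{ij}=\partial_j\xi_i$.

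\subsubsection*{Steady waves}
Let $\gamma\in C^\infty(\R)$. A \emph{wave} consists of a periodic domain $\Omega$, bounded by the bed $Y=0$ and a smooth embedded curve $S\subset\{Y>0\}$, and a function $\psi\in C^\infty(\overline\Omega)$ with
\begin{subequations}\label{eq:steady}
\begin{align}
\Delta\psi&=-\gamma(\psi)&&\text{in }\Omega,\\
\tfrac12|\nabla\psi|^2+g(Y-h)=Q,\quad\psi&=0&&\text{on }S,\label{eq:bernoulli}\\
\psi&=-m&&\text{on }Y=0.
\end{align}
\end{subequations}
Here $g>0$, and $Q$, $h$, $m$ are constants. We always assume $\nabla\psi\ne0$ on $S$. After reflecting in $X$ if necessary, which replaces $\gamma$ by $-\gamma(-\,\cdot)$, we may assume that $\nabla\psi$ points out of the fluid there. The wave is \emph{symmetric} if $\Omega$ and $\psi$ are invariant under $X\mapsto-X$.

We abbreviate $\gamma=\gamma(\psi)$ and put
\[
U=(\psi_Y,-\psi_X,0),\qquad V=|U|,\qquad D=U\cdot\nabla,\qquad\DD=\partial_t+D.
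\]
Then $\curl U=\gamma e_3$ and $DU=-\nabla p-ge_2$, where $p$ is the pressure, normalized to vanish on $S$. Where $V\neq0$, let $\tb=U/V=(\cos\vartheta,\sin\vartheta,0)$ and $\nb=\nabla\psi/V$, and let $s$ be arclength along the streamlines. The equations $\dv U=0$ and $\curl U=\gamma e_3$ give
\begin{equation}\label{eq:frame}
(\tb\cdot\nabla)U=V_s\tb+V\vartheta_s\nb,\qquad(\nb\cdot\nabla)U=(V\vartheta_s-\gamma)\tb-V_s\nb.
\end{equation}
On $S$ we have $\nabla p=-N\nb$ with
\begin{equation}\label{eq:N}
N=g\cos\vartheta+V^2\vartheta_s.
\end{equation}
The \emph{Taylor sign condition} is $N>0$.

\subsubsection*{The Langmuir discriminant}
For a streamline $\Gamma$ which is closed modulo $L$ and free of stagnation points, define
\begin{equation}\label{eq:Lambda}
T=\oint_\Gamma\frac{ds}V,\qquad\Lambda=-\frac{2\gamma}T\oint_\Gamma\frac{d\vartheta}{V^2}.
\end{equation}
Near $\Gamma$, both are smooth functions of $\psi$.

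\begin{lemma}\label{lma:Lambda}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item We have $dT/d\psi=\gamma\oint_\Gamma V^{-3}ds-2\oint_\Gamma V^{-2}d\vartheta$.
\item Suppose that $S$ is not flat and that $\vartheta$ has a continuous branch on $S$ with $|\vartheta|\le\pi$. Then $\Lambda$ has the sign of $\gamma$ on all streamlines sufficiently close to $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The period $T$ is the flux of $V^{-2}\nabla\psi$ through $\Gamma$. By \eqref{eq:frame}, this field has divergence $\gamma V^{-2}-2\vartheta_sV^{-1}$. The divergence theorem and the coarea formula give (i).

In (ii), the branch $\vartheta$ is bounded and hence periodic. By \eqref{eq:bernoulli}, we have $d(V^{-2})=2gV^{-4}\sin\vartheta\,ds$ on $S$. Therefore
\[
-\oint_S\frac{d\vartheta}{V^2}=2g\oint_S\frac{\vartheta\sin\vartheta}{V^4}\,ds>0,
\]
and the claim follows by continuity.
\end{proof}

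\begin{remark}
For a small wave with streamline displacement $\ep\zeta(Y)\cos kX$, one finds $\Lambda=2\ep^2k^2\gamma\zeta\zeta'/V$ to leading order. For a weak current, $V^2\Lambda$ is then the product of the shear of the current and that of the Stokes drift. Thus $\Lambda>0$ is a finite-amplitude form of the criteria in \cite{Craik77,Craik82,PS}.
\end{remark}

\subsubsection*{The linearized problem}
We regard the wave as a $Z$-independent flow in $\Omega\times\R$. Perturbations $u$ of the velocity and $q$ of the pressure, and the normal displacement $\eta$ of the surface, satisfy to first order
\begin{subequations}\label{eq:lin}
\begin{align}
\DD u+(u\cdot\nabla)U+\nabla q=0,\quad\dv u&=0&&\text{in }\Omega\times\R,\\
q=N\eta,\quad\DD(V\eta)&=Vu\cdot\nb&&\text{on }S\times\R,\\
u_2&=0&&\text{on }Y=0.
\end{align}
\end{subequations}
Let $\LL\xi=D\xi-(\xi\cdot\nabla)U$ be the Lie derivative of a vector field. We shall work with the following system for a displacement $\xi$ and a potential $\phi$:
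\begin{subequations}\label{eq:disp}
\begin{align}
(\partial_t+\LL)\xi-\gamma\,\xi\times e_3-\nabla\phi=F_1,\quad\dv\xi&=F_2&&\text{in }\Omega\times\R,\label{eq:disp1}\\
\DD\phi+N\xi\cdot\nb&=F_3&&\text{on }S\times\R,\label{eq:disp2}\\
\xi_2&=0&&\text{on }Y=0.
\end{align}
\end{subequations}
If $F=(F_1,F_2,F_3)$ vanishes, then
\[
u=(\partial_t+\LL)\xi,\qquad q=-\DD\phi,\qquad\eta=\xi\cdot\nb
\]
solve \eqref{eq:lin}. To see this, apply $\A=\DD+(\nabla U)^{\mathsf T}$, the Lie derivative of covector fields, to $u=\gamma\,\xi\times e_3+\nabla\phi$. Since the vorticity $\gamma e_3$ is invariant under the flow, we obtain $\A u=\gamma\,u\times e_3+\nabla\DD\phi$. This is the momentum equation, because
\begin{equation}\label{eq:cross}
\gamma\,w\times e_3=(\nabla U)^{\mathsf T}w-(w\cdot\nabla)U\quad\text{for every vector }w.
\end{equation}
The other equations follow from $\dv u=\DD\dv\xi$ and $u\cdot\nabla\psi=\DD(\xi\cdot\nabla\psi)$.

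A \emph{roll mode} with growth rate $\sigma>0$ and wavenumber $\ell>0$ is a nonzero smooth solution of \eqref{eq:disp} with $F=0$ of the form
\begin{equation}\label{eq:ansatz}
e^{\sigma t}(\xi_\parallel\cos\ell Z,\ \xi_3\sin\ell Z),\qquad e^{\sigma t}\phi\cos\ell Z,
\end{equation}
with real coefficients depending on $(X,Y)$. We use the same letters for such fields and for their coefficients. The gradient then becomes $\nabla_\ell\phi=(\phi_X,\phi_Y,-\ell\phi)$, and the divergence becomes $\dv\xi_\parallel+\ell\xi_3$. For auxiliary purposes we also allow $\ell=0$, in which case third components are omitted.

\subsubsection*{Action-angle variables}
From now on, except in Section \ref{sec:stagnation}, the wave is symmetric and $\nabla\psi\neq0$ in $\overline\Omega$. The streamlines are then closed, foliate $\overline\Omega$, and cross the segment $X=0$ once. Let $I\in[0,I_0]$ be the area below a streamline and $\nu(I)=1/T$. Let $\theta\in\R/\Z$ be $\nu$ times the travel time from $X=0$. Then
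\[
dX\wedge dY=d\theta\wedge dI,\qquad d\psi=\nu\,dI,\qquad D=\nu\partial_\theta,
\]
and the reflection $X\mapsto-X$ becomes $\theta\mapsto-\theta$. Let $e_\theta=U/\nu$ and $e_I$ be the coordinate vector fields, and let $\langle\cdot\rangle$ be the mean over $\theta$. With $M=\langle|e_\theta|^{-2}\rangle=\nu^3\oint V^{-3}ds$, Lemma \ref{lma:Lambda}(i) gives
\begin{equation}\label{eq:key}
\gamma\nu'+\gamma^2M=-\nu^2\Lambda,\qquad\text{where }\nu'=d\nu/dI.
\end{equation}
We write
\[
u=ae_\theta+ce_I+u_3e_3,\qquad\xi=\alpha e_\theta+\beta e_I+\xi_3e_3.
\]
Then $\dv u_\parallel=a_\theta+c_I$, and $u\cdot\nb\,ds=c\,d\theta$ on $S$. For $\Real\sigma>0$, the equation $(\sigma+\LL)\xi=u$ has the unique solution
\begin{equation}\label{eq:xi}
\beta=(\sigma+D)^{-1}c,\qquad\alpha=(\sigma+D)^{-1}(a+\nu'\beta),\qquad\xi_3=(\sigma+D)^{-1}u_3.
\end{equation}
In particular, the velocity $u$ of a roll mode is not zero.

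\subsubsection*{The functional-analytic setting}
Let $\HH$ be the orthogonal complement in $L^2(\Omega;\R^3)$ of the closed space $\{\nabla_\ell\phi:\phi\in H^1(\Omega),\ \phi|_S=0\}$. Thus
\[
\HH=\{u\in L^2:a_\theta+c_I+\ell u_3=0,\ c=0\text{ on }I=0\},
\]
with no condition on $S$. We denote the $L^2$ product and norm by $(\cdot,\cdot)$ and $\|\cdot\|$. The reflection $X\mapsto-X$ induces an orthogonal involution $\RR$ of $\HH$, given by
\[
\RR(a,c,u_3)(\theta,I)=(-a,c,u_3)(-\theta,I).
\]
Let $\HH_\pm$ be its eigenspaces for the eigenvalues $\pm1$, and let $\HH^\circ=\{u\in\HH:\langle c\rangle=0\}$. Notice that $\HH_-\subset\HH^\circ$.

With $G=N/|e_\theta|$ and $\alpha$, $\beta$ as in \eqref{eq:xi}, define the bilinear form
\begin{equation}\label{eq:B}
B_\sigma(u,\hat u)=(u,\hat u)-\int_\Omega\gamma(\hat a\beta-\hat c\alpha)+\int_S\hat c\,(\sigma+D)^{-1}(G\beta)\,d\theta.
\end{equation}
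Our reformulation of the eigenvalue problem is to find the kernel of
\[
b_\sigma(u,\hat u)\coloneqq B_\sigma(u,\RR\hat u).
\]

\section{On the reformulation}\label{sec:reform}
We first show that $b_\sigma$ is a symmetric compact perturbation of the reflection, and then that its kernel consists of roll modes. Write
\[
[f,\hat f]=\iint f(\theta,I)\hat f(-\theta,I)\,d\theta\,dI,
\]
and let $[\cdot,\cdot]_S$ be the same pairing on $S$. Let $J=(1-\partial_\theta^2)^{-1/2}$ and
\[
|u|_w=\|Jc\|_{L^2(\Omega)}+\|Jc\|_{L^2(S)}.
\]

\begin{lemma}\label{lma:compact}
The seminorm $|\cdot|_w$ is compact on $\HH$, and
\begin{equation}\label{eq:b}
b_\sigma(u,\hat u)=(u,\RR\hat u)+[\gamma\beta,\hat a]+[\gamma a,\hat\beta]+[\gamma\nu'\beta,\hat\beta]+[G\beta,\hat\beta]_S.
\end{equation}
The operator representing $b_\sigma$ is $\RR+K_\sigma$, where $K_\sigma$ is compact, holomorphic in $\Real\sigma>0$, self-adjoint for real $\sigma$, and tends to zero in norm as $\sigma\to+\infty$. The restriction of $b_\sigma$ to $\HH^\circ$ extends norm-continuously to $\sigma=0$, and
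\begin{equation}\label{eq:odd}
b_\sigma(z,z)\le-\|z\|^2+C\|z\|\,|z|_w\qquad\text{for all }z\in\HH_-,\ \sigma\ge0.
\end{equation}
\end{lemma}
\begin{proof}
Since $\partial_IJc=-J(a_\theta+\ell u_3)$, the map $u\mapsto Jc$ is bounded from $\HH$ to $H^1(\Omega)$. Hence $|\cdot|_w$ is compact. The operator $(\sigma+D)^{-1}$ is symmetric with respect to $[\cdot,\cdot]$, so \eqref{eq:b} follows from \eqref{eq:xi} and \eqref{eq:B}. The right-hand side of \eqref{eq:b} is symmetric because $G$ is even.

The function $\beta$ is obtained from $Jc$ by the Fourier multiplier
\[
\frac{(1+4\pi^2j^2)^{1/2}}{\sigma+2\pi ij\nu(I)},\qquad j\in\Z.
\]
As $\nu$ is bounded below, this multiplier is bounded and holomorphic in $\Real\sigma>0$. It tends to zero strongly as $\sigma\to+\infty$. On the modes $j\ne0$ it is uniformly bounded and Lipschitz in $\sigma\ge0$. All remaining claims follow from \eqref{eq:b} and the compactness of $|\cdot|_w$.
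\end{proof}

\begin{lemma}\label{lma:equivalence}
For $\sigma,\ell>0$, the kernel of $b_\sigma$ consists of the velocities of the roll modes, together with $0$. For each $\ell\ge0$, the problem obtained by inserting \eqref{eq:ansatz} into \eqref{eq:disp}, with data of the same form, has a solution operator which is meromorphic in $\Real\sigma>0$. Its Laurent coefficients map smooth data to smooth functions.
\end{lemma}
\begin{proof}
By subtracting $(\int_0^IF_2\,dI)e_I$ from $\xi$, we may assume $F_2=0$. By \eqref{eq:xi}, $\xi$ lies in $\HH$ if and only if $u=(\sigma+\LL)\xi$ does. Condition \eqref{eq:disp2} says that $\phi|_S=(\sigma+D)^{-1}(F_3-G\beta)$. For $\hat u\in\HH$ we have
\[
(\nabla_\ell\phi,\hat u)=\int_S\phi\,\hat c\,d\theta,\qquad\hat u\cdot(\xi\times e_3)=\hat a\beta-\hat c\alpha.
\]
In view of the definition of $\HH$, the problem with $u\in\HH$ and $\phi\in H^1(\Omega)$ is therefore equivalent to
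\[
B_\sigma(u,\hat u)=(F_1,\hat u)+\int_S\hat c\,(\sigma+D)^{-1}F_3\,d\theta\qquad\text{for all }\hat u\in\HH.
\]
By Lemma \ref{lma:compact} and the analytic Fredholm theorem, its solution operator is meromorphic.

It remains to prove regularity for smooth data. Suppose that $u\in H^j(\Omega)$ for some $j\ge0$. The operator
\[
(\sigma+D)^{-1}f=\int_0^\infty e^{-\sigma t}f(\theta-\nu t,I)\,dt
\]
preserves $H^j$, so $\xi\in H^j$. By \eqref{eq:disp1}, $\phi$ and $u_3=-\ell\phi+F_1\cdot e_3$ belong to $H^{j+1}$. Modulo smooth functions,
\[
\dv u_\parallel=-\ell u_3\in H^j,\qquad\curl u_\parallel=-\dv(\gamma\xi_\parallel)=\gamma\ell\xi_3-\xi\cdot\nabla\gamma\in H^j.
\]
On $S$ we have $c\in H^{j-1/2}$, hence $\beta\in H^{j+1/2}$ and $\phi\in H^{j+3/2}$. Consequently
\[
u\cdot\tb=\gamma\,\xi\cdot\nb+\phi_s+F_1\cdot\tb\in H^{j+1/2}(S),
\]
while the normal component of $u$ vanishes on the bed. Elliptic regularity for the div-curl system gives $u\in H^{j+1}$. These estimates are locally uniform in $\sigma$, so the statement on Laurent coefficients follows from Cauchy's formula.
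\end{proof}

\section{Waves of large amplitude}\label{sec:large}
\subsection{Infinitely many roll modes}
Let $n_\ell(\sigma)$ be the number of linearly independent roll modes with wavenumber $\ell$ and growth rate greater than $\sigma$. It is finite for $\sigma>0$ by Lemma \ref{lma:compact} and the analytic Fredholm theorem.

\begin{theorem}\label{thm:weyl}
For every symmetric wave without stagnation points and every $\ell>0$,
\[
\liminf_{\sigma\to0}\,\sigma\,n_\ell(\sigma)\ge\frac\ell\pi\int_{-m}^0\sqrt{\max\{\Lambda,0\}}\,d\psi.
\]
Thus, if $\Lambda>0$ on one streamline, there are infinitely many roll modes for every $\ell>0$. This is the case if $\gamma(0)>0$, $S$ is not flat and $|\vartheta|\le\pi$ on $S$.
\end{theorem}
\begin{proof}
We construct a large subspace on which $b_\sigma$ is negative. For a function $\rho\in C_c^\infty((0,I_0))$ of $I$, let
\[
v_\rho=\rho e_I-\ell^{-1}\rho'e_3\in\HH_+.
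\]
For this field $a=0$ and $\beta=\rho/\sigma$. For $z\in\HH_-$ with components $(a,c,z_3)$, formula \eqref{eq:b} therefore gives
\begin{equation}\label{eq:vrho}
b_\sigma(v_\rho,v_\rho)=\|v_\rho\|^2+\sigma^{-2}\!\int\gamma\nu'\rho^2\,dI,\qquad b_\sigma(v_\rho,z)=\sigma^{-1}\!\int\gamma\rho\langle a\rangle\,dI.
\end{equation}
Since $e_\theta\cdot\nabla\theta=1$ and $e_\theta\cdot\nabla I=0$, we have $\nabla\theta=|e_\theta|^{-2}e_\theta+\mu\nabla I$ for a smooth function $\mu$. As $a=z\cdot\nabla\theta$ and $c=z\cdot\nabla I$, it follows that
\[
|\langle a\rangle|\le M^{1/2}\langle|z|^2\rangle^{1/2}+|\langle\mu c\rangle|.
\]
Moreover, $\langle\mu c\rangle=\langle J^{-1}\mu\cdot Jc\rangle$ is bounded in $L^2$ by $C|z|_w$.

Fix a small $\delta>0$. By compactness there is a closed subspace $\NN\subset\HH_-$ of finite codimension $d$ on which $|z|_w\le\delta\|z\|$. It does not depend on $\sigma$. For $z\in\NN$ we obtain, using \eqref{eq:odd},
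\begin{align*}
b_\sigma(z,z)&\le-(1-C\delta)\|z\|^2,\\
|b_\sigma(v_\rho,z)|&\le\sigma^{-1}\bigl(\|\gamma M^{1/2}\rho\|+C\delta\|\rho\|\bigr)\|z\|,
\end{align*}
with $C$ independent of $\delta$ and $\sigma$. Young's inequality and \eqref{eq:key} now yield
\begin{multline*}
b_\sigma(v_\rho+z,v_\rho+z)\\
\le\int\Bigl(\ell^{-2}\rho'^2+\langle|e_I|^2\rangle\rho^2-\sigma^{-2}(\nu^2\Lambda-C\delta)\rho^2\Bigr)dI-\delta\|z\|^2.
\end{multline*}
By Weyl's law for Sturm--Liouville operators, the integral is negative definite on a subspace of $C_c^\infty((0,I_0))$ of dimension
\[
\frac\ell{\pi\sigma}\left(\int\sqrt{\max\{\nu^2\Lambda-C\delta,0\}}\,dI+o(1)\right)\qquad\text{as }\sigma\to0.
\]
By Lemmas \ref{lma:count} and \ref{lma:equivalence}, $n_\ell(\sigma)$ is at least this dimension minus $d$. Let $\sigma\to0$, then $\delta\to0$, and recall that $\nu\,dI=d\psi$. The last assertion is Lemma \ref{lma:Lambda}(ii).
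\end{proof}

\subsection{Waves with stagnation points}\label{sec:stagnation}
The same criterion gives unstable spectrum for arbitrary waves, which may be asymmetric and contain any number of critical layers.

\begin{theorem}\label{thm:short}
Suppose that $\Lambda>0$ on a closed streamline $\Gamma\subset\Omega$ without stagnation points. Then there is $\sigma_*>0$ such that every $\sigma\in(0,\sigma_*)$ is an approximate eigenvalue of \eqref{eq:lin} in the following sense. For all large $\ell$ there are smooth $u^\ell$ and $q^\ell$, proportional to $e^{i\ell Z}$ and compactly supported in $\Omega$, with $\dv u^\ell=0$ and
\[
\|(\sigma+D)u^\ell+(u^\ell\cdot\nabla)U+\nabla q^\ell\|\le C\ell^{-1/2}\|u^\ell\|,\qquad u^\ell\ne0.
\]
The hypothesis holds if $\gamma(0)>0$, $S$ is not flat and $|\vartheta|\le\pi$ on $S$.
\end{theorem}
The boundary conditions in \eqref{eq:lin} then hold exactly, with $\eta=0$.
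\begin{proof}
Let $\Phi=\mu\psi+Z$ with a large constant $\mu$, so that $D\Phi=0$. Along a trajectory on $\Gamma$, consider
\begin{equation}\label{eq:amplitude}
\dot w+(w\cdot\nabla)U+\varpi\nabla\Phi=0,\qquad w\cdot\nabla\Phi=0,
\end{equation}
for a vector $w$ and a scalar $\varpi$. Put $A_1=U\cdot w$ and $A_2=\nabla\psi\cdot w$. Then $w_3=-\mu A_2$ and $\varpi=\mu\dot A_2$. By \eqref{eq:frame}, the $\tb$- and $\nb$-components of \eqref{eq:amplitude} read
\[
\dot A_1=\gamma A_2,\qquad\frac d{dt}\bigl((\mu^2+V^{-2})A_2\bigr)=-2V^{-2}\dot\vartheta A_1.
\]
In the variables $A_1$ and $\gamma(\mu+\mu^{-1}V^{-2})A_2$, the coefficients of this $T$-periodic system are $O(\mu^{-1})$. By \eqref{eq:Lambda}, its monodromy matrix is
\[
\mathrm{Id}+\frac T\mu\begin{pmatrix}0&1\\\Lambda&0\end{pmatrix}+O(\mu^{-2}).
\]
Hence it has a real Floquet exponent $\mu^{-1}\sqrt\Lambda+O(\mu^{-2})$, which is continuous in $\mu$ and so takes every small positive value $\sigma$. For the corresponding $\mu$ we obtain $w\ne0$ and $\varpi$, smooth on $\Gamma$, with
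\[
(\sigma+D)w+(w\cdot\nabla)U+\varpi\nabla\Phi=0.
\]
Extend them smoothly to a neighborhood of $\Gamma$, keeping $w\cdot\nabla\Phi=0$. In this neighborhood let $\rho_\ell=\rho(\ell^{1/2}(\psi-\psi|_\Gamma))$ with $0\ne\rho\in C_c^\infty(\R)$, and set
\[
u^\ell=\frac1{i\ell}\curl\Bigl(\rho_\ell e^{i\ell\Phi}\frac{w\times\nabla\Phi}{|\nabla\Phi|^2}\Bigr),\qquad q^\ell=\frac1{i\ell}\rho_\ell e^{i\ell\Phi}\varpi.
\]
Then $u^\ell=\rho_\ell e^{i\ell\Phi}w+O(\ell^{-1/2})$ and $\nabla q^\ell=\rho_\ell e^{i\ell\Phi}\varpi\nabla\Phi+O(\ell^{-1/2})$. The first expansion survives an application of $D$, since $D\psi=D\Phi=0$. The supports lie within distance $O(\ell^{-1/2})$ of $\Gamma$. The residual is therefore $O(\ell^{-1/2})$ pointwise on them, which proves the estimate. The last assertion is again Lemma \ref{lma:Lambda}(ii).
\end{proof}

\section{Waves of small amplitude}\label{sec:small}
For small waves no sign condition is needed. The reason is that the rolls refract the wave, and that this feedback is destabilizing for both signs of the shear.

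We recall the local curve of \cite[Theorem 4.1]{WW}. It bifurcates from a laminar flow of depth $h$ and velocity $V_0(Y)$, which we assume to be positive on $[0,h]$. We take $L=2\pi/k$ to be the minimal period of its waves and denote its parameter by $\ep$. The waves are symmetric and admit a first-order expansion in $\ep$, valid in $C^2$ after flattening the domain. Their area per period is $Lh+O(\ep^2)$. To first order, their streamlines are displaced vertically by $\ep\zeta(Y)\cos kX$, where $\zeta\not\equiv0$ solves
\begin{equation}\label{eq:zeta}
(V_0^2\zeta')'=k^2V_0^2\zeta,\qquad\zeta(0)=0,\qquad V_0(h)^2\zeta'(h)=g\zeta(h).
\end{equation}
(This is the dispersion relation of \cite{WW}, with $-V_0\zeta$ in the role of their function $\beta$.)

\begin{theorem}\label{thm:small}
Suppose that $V_0>0$ is not constant. Then for every sufficiently small $\ell>0$ there are $\delta,\ep_0>0$ such that each wave on the local curve with $0<|\ep|<\ep_0$ has a roll mode with wavenumber $\ell$ and growth rate $\sigma>\delta|\ep|$.
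\end{theorem}
For comparison, the Benjamin--Feir growth rate is of order $\ep^2$.
\begin{proof}
We may take $\ep>0$. We identify the spaces $\HH$ for different $\ep$ through the components $(a,c,u_3)$, after a rescaling of $I$ and $c$ by a factor $1+O(\ep^2)$ which plays no role. By \eqref{eq:b} and the proof of Lemma \ref{lma:compact}, as $(\ep,\sigma)\to0$ the forms $b_\sigma$ converge in norm on $\HH^\circ$ to the form $b_0$ of the laminar flow. By parity, $\HH_-$ and $\HH_+\cap\HH^\circ$ are $b_0$-orthogonal.

\emph{Step 1: The laminar form.} Here $\theta=X/L$, $I=LY$ and $\gamma=-V_0'$. Every $u\in\HH^\circ$ can be written as $u=\langle u_1\rangle e_1+\LL\xi$, where $\xi\in\HH$ has zero mean in $X$. We have
\[
\LL\xi=V_0\partial_X\xi-V_0'\xi_2e_1,\qquad\LL\xi-\gamma\,\xi\times e_3=V_0\partial_X\xi-V_0'\xi_1e_2.
\]
Inserting this in \eqref{eq:B} and integrating by parts in $X$, we find for $u\in\HH_\pm\cap\HH^\circ$ that
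\begin{equation}\label{eq:laminar}
\pm b_0(u,u)=\int_\Omega\bigl(\langle u_1\rangle^2+V_0^2|\partial_X\xi|^2\bigr)-g\int_S\xi_2^2\,dX.
\end{equation}
This form is diagonal in the Fourier modes. Let $\xi_2=f(Y)\cos jkX$ or $\xi_2=f(Y)\sin jkX$. Minimizing over $\xi_1$ and $\xi_3$ under the divergence constraint gives
\begin{equation}\label{eq:min}
\min\int_\Omega V_0^2|\partial_X\xi|^2=\frac L2\int_0^hV_0^2\Bigl(\frac{j^2k^2}{j^2k^2+\ell^2}f'^2+j^2k^2f^2\Bigr)dY.
\end{equation}
The minimum $g_j$ of $\int_0^hV_0^2(f'^2+j^2k^2f^2)\,dY$ subject to $f(0)=0$ and $f(h)=1$ is strictly increasing in $j$. By \eqref{eq:zeta}, $g_1=g$, with minimizer proportional to $\zeta$. We draw three conclusions.

First, the choice $\xi_2=\zeta\sin kX$ gives some $u_+\in\HH_+\cap\HH^\circ$, in the first Fourier mode, with $b_0(u_+,u_+)<0$.

Second, let $\NN\subset\HH_-$ be the subspace of codimension one on which the first Fourier coefficient of $c|_S$ vanishes. By \eqref{eq:min}, for elements of $\NN$ the boundary term in \eqref{eq:laminar} is at most $(1+\ell^2/k^2)g/g_2$ times $\int_\Omega V_0^2|\partial_X\xi|^2$. Hence there is $c_0>0$ such that, for all small $\ell$,
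\[
b_0(z,z)\le-c_0\|z\|^2\qquad\text{for }z\in\NN.
\]

Third, let
\[
\xi^0=(-k^{-1}\zeta'\sin kX,\ \zeta\cos kX,\ 0),\qquad z^0=\LL\xi^0\in\HH_-.
\]
By \eqref{eq:zeta}, $\xi^0$ and $\phi^0=V_0\xi^0_1$ form a steady, $Z$-independent solution of \eqref{eq:disp} with $F=0$. Thus $b_0(z^0,z)=\int_\Omega\phi^0\dv z_\parallel=-\ell\int_\Omega\phi^0z_3$ for $z\in\HH_-$, and
\[
b_0(z^0,z^0)=0,\qquad|b_0(z^0,z)|\le C_1\ell\|z\|.
\]
The constants $C_1$, $C_2$, $C_3$ in this proof do not depend on $\ell$.

\emph{Step 2: Coupling to a roll.} Choose $\rho\in C_c^\infty((0,I_0))$ such that $\gamma\rho\ge0$ and $\gamma\rho\not\equiv0$ for the laminar flow. For the wave with parameter $\ep$, put
\[
\sigma=\delta\ep,\qquad\chi=\frac{\gamma\rho}{\langle|e_\theta|^2\rangle},\qquad y=\delta v_\rho+\ep^{-1}\chi e_\theta.
\]
Notice that $\chi e_\theta\in\HH_-$. By \eqref{eq:b}, \eqref{eq:vrho}, \eqref{eq:key} and the inequality $\langle|e_\theta|^2\rangle^{-1}\le M$,
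\begin{align*}
b_\sigma(y,y)&=\delta^2\|v_\rho\|^2+\ep^{-2}\!\int\Bigl(\gamma\nu'+\frac{\gamma^2}{\langle|e_\theta|^2\rangle}\Bigr)\rho^2\,dI\\
&\le\delta^2\|v_\rho\|^2-\ep^{-2}\!\int\nu^2\Lambda\rho^2\,dI\le\delta^2\|v_\rho\|^2+C_2.
\end{align*}
In the last step we used $\Lambda=O(\ep^2)$. This holds because $\oint d\vartheta=0$, while $\vartheta_s$ and the oscillation of $V$ along a streamline are $O(\ep)$. Likewise $b_\sigma(y,u_+)=\delta(v_\rho,u_+)\to0$ as $\ep\to0$, and for $z\in\HH_-$,
\begin{equation}\label{eq:coupling}
b_\sigma(y,z)=-\ep^{-1}\!\int\chi\,\Bigl\langle\bigl(|e_\theta|^2-\langle|e_\theta|^2\rangle\bigr)a+(e_\theta\cdot e_I)c\Bigr\rangle\,dI.
\end{equation}
The streamlines are graphs $Y=H(X,I)$, where $H=I/L+\ep\zeta(I/L)\cos kX+o(\ep)$ in $C^2$, and $\theta=\int_0^XH_I\,dX$. Therefore the position map is $(L\theta,I/L)+\ep\xi^0_\parallel+o(\ep)$ in $C^1$. It follows that the functional \eqref{eq:coupling} converges in norm to $-W$, where
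\[
W(z)=L\int\chi\,\bigl\langle2z_1\partial_X\xi^0_1+z_2(\partial_X\xi^0_2+\partial_Y\xi^0_1)\bigr\rangle\,dI
\]
is evaluated at $\ep=0$. Clearly $|W(z)|\le C_3\|z\|$. Since
\[
z^0=\bigl(-(V_0\zeta)'\cos kX,\ -kV_0\zeta\sin kX,\ 0\bigr),
\]
the mean in $W(z^0)$ equals $(V_0\zeta)'\zeta'+\frac12V_0\zeta(\zeta''+k^2\zeta)$. By \eqref{eq:zeta} we conclude that
\[
W(z^0)=L\int\chi V_0(\zeta'^2+k^2\zeta^2)\,dI>0.
\]

\emph{Step 3: Conclusion.} Choose, in this order, $\tau>0$ with
\[
2\tau W(z^0)\ge C_2+2+(C_3+1)^2/c_0,
\]
then $\ell$ small with $C_1\tau\ell\le1$, and then $\delta$ with $\delta^2\|v_\rho\|^2\le1$ at $\ep=0$. Let $u=r_1(y+\tau z^0)+r_2u_++z$ with $r_1,r_2\in\R$ and $z\in\NN$. As $\ep\to0$,
\begin{align*}
b_\sigma(u,u)\le{}&-\bigl(1+(C_3+1)^2/c_0\bigr)r_1^2+2(C_3+1)|r_1|\|z\|-c_0\|z\|^2\\
&+r_2^2\,b_0(u_+,u_+)+o(1)\bigl(r_1^2+r_2^2+\|z\|^2\bigr).
\end{align*}
For small $\ep$ this is negative unless $(r_1,r_2,z)=0$. Lemma \ref{lma:count}, with $\dim\VV=2$ and $d=1$, and Lemma \ref{lma:equivalence} complete the proof.
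\end{proof}

\section{Nonlinear instability}\label{sec:nonlinear}
\subsection{General conclusions}
By a \emph{classical solution} we mean a solution of the three-dimensional free-boundary Euler equations with gravity which is $L$-periodic in $X$ and $2\pi/\ell$-periodic in $Z$. Its free surface is of class $C^1$ in space and time and disjoint from the bed. Its velocity $v$ and its pressure are $C^1$ up to the boundary of the fluid domain $\Omega_t$. Integrals are taken over one period cell.

\begin{theorem}\label{thm:nonlinear}
Suppose that a symmetric wave without stagnation points satisfies $N>0$ on $S$ and has a roll mode with growth rate $\sigma$ and wavenumber $\ell$. Then there are $r>0$ and $t_1\in\R$ with the following property. For every small $\epsilon>0$ there are smooth initial data, within distance $O(\epsilon)$ of the wave in every $C^j$ norm, such that every classical solution with these data on $[0,T_\epsilon]$, where $T_\epsilon=t_1+\sigma^{-1}|\ln\epsilon|$, satisfies one of the following:
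\begin{enumerate}[label=(\roman*)]
\item $\|v(T_\epsilon)-\bar v\|_{L^2(\Omega_{T_\epsilon})}\ge r$ for every $Z$-independent vector field $\bar v$;
\item the free surface leaves the $r$-neighborhood of $S\times\R$ at some time in $[0,T_\epsilon]$.
\end{enumerate}
If $p>0$ in $\overline\Omega\setminus S$, then (i) holds.
\end{theorem}
In case (i) the flow has moved a fixed distance away from \emph{all} two-dimensional flows. We do not exclude that the solution ceases to be classical before time $T_\epsilon$, which would also mean instability.

\begin{proof}
We first note that $S$ is a graph with finite slope. The angle $\vartheta$ is periodic on the embedded curve $S$ and may be taken to vanish at a highest point. By \eqref{eq:N}, $\vartheta_s>0$ wherever $\cos\vartheta=0$. A periodic function cannot cross a value in one direction only, so $|\vartheta|<\pi/2$.

\emph{Step 1: The equations on a fixed domain.} Let $\XX=\mathrm{id}+\xi$, and consider \eqref{eq:disp} with
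\begin{equation}\label{eq:F}
F_1=-(\nabla\xi)^{\mathsf T}\DD\xi,\qquad F_2=1+\dv\xi-\det\nabla\XX,\qquad F_3=\tfrac12|\DD\xi|^2.
\end{equation}
These are polynomials in the derivatives of $\xi$, without constant or linear terms. By \eqref{eq:cross}, equations \eqref{eq:disp1} become
\[
(\nabla\XX)^{\mathsf T}\DD\XX=U+\nabla(\phi+U\cdot\xi),\qquad\det\nabla\XX=1.
\]
We apply $\A$ to the first one and use
\begin{gather*}
\A\bigl((\nabla\XX)^{\mathsf T}\DD\XX\bigr)=(\nabla\XX)^{\mathsf T}\DD^2\XX+\tfrac12\nabla|\DD\XX|^2,\\
\A\nabla=\nabla\DD,\qquad\A U=\nabla(\tfrac12V^2-p-gY).
\end{gather*}
The result is
\[
(\nabla\XX)^{\mathsf T}(\DD^2\XX+ge_2)+\nabla\Pi=0,\qquad\Pi\coloneqq p+\xi\cdot\nabla p+\tfrac12|\DD\xi|^2-\DD\phi.
\]
Condition \eqref{eq:disp2} says that $\Pi=0$ on $S\times\R$. Hence $\DD\XX\circ\XX^{-1}$ and $\Pi\circ\XX^{-1}$ are the velocity and the pressure of a solution of the free-boundary Euler equations in $\XX(t,\Omega\times\R)$. If \eqref{eq:disp} and \eqref{eq:F} hold only up to errors, then the Euler equations hold up to errors bounded by these and their derivatives.

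\emph{Step 2: An approximate solution.} Fix an integer $n\geq3$. For $t\to-\infty$ we look for
\[
(\xi,\phi)=\sum_{j=1}^ne^{j\sigma t}(\xi^j,\phi^j)(t),
\]
where the first term is the roll mode and each $(\xi^j,\phi^j)$ is a polynomial in $t$ with smooth coefficients. The nonlinear terms \eqref{eq:F} preserve parity in $Z$. At order $j$ we must therefore solve \eqref{eq:disp} with a finite sum of data $t^ie^{j\sigma t}\hat F$, each of which has a single wavenumber in $\{0,\ell,\dots,j\ell\}$. If $\mathcal S$ is the corresponding solution operator from Lemma \ref{lma:equivalence}, a solution of the required form is
\[
\operatorname*{Res}_{\kappa=j\sigma}\ \frac{i!\,e^{\kappa t}}{(\kappa-j\sigma)^{i+1}}\,\mathcal S(\kappa)\hat F.
\]
The resulting pair solves \eqref{eq:disp} and \eqref{eq:F} up to errors $O(e^{n\sigma t})$ in every space-time $C^j$ norm, and $\xi_2=0$ on the bed exactly.

For $t\le t_*(n)$, the domain $\Omega_t^a=\XX(t,\Omega\times\R)$ lies below a graph $S_t^a$. By Step 1 it carries an approximate velocity $v^a$ and pressure $p^a$. The surface $S^a_t$ moves with $v^a$, and on compact subsets of $\Omega\times\R$,
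\begin{equation}\label{eq:va}
v^a=U+e^{\sigma t}(u_\parallel\cos\ell Z,\ u_3\sin\ell Z)+o(e^{\sigma t}),
\end{equation}
where $u\ne0$ is the velocity of the roll mode.

We now pass to fields on the half-space $Y>0$. Extend $v^a_1$ and $v^a_3$ smoothly, vanishing for large $Y$, to functions $\tilde v_1$ and $\tilde v_3$. Put $\tilde v_2=-\int_0^Y(\partial_X\tilde v_1+\partial_Z\tilde v_3)\,dY$. Then $\tilde v$ is exactly divergence free and tangent to the bed, and $\tilde v-v^a=O(e^{n\sigma t})$ in $\Omega^a_t$ with all derivatives. Subtract from $p^a$ its value on $S^a_t$, viewed as a function of $(t,X,Z)$, which is also $O(e^{n\sigma t})$. Since $N>0$, the result has a smooth extension $\tilde p$ which is negative above $S^a_t$ and equals $-1$ for large $Y$.

If $p>0$ in $\overline\Omega\setminus S$, let $f=0$. Otherwise choose $r_0>0$ and a smooth function $f\ge0$, supported in $\{x\in\overline\Omega:\dist(x,S)\ge2r_0\}$, such that $p+f>0$ in $\overline\Omega\setminus S$. Put
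\[
P=\tilde p+f,\qquad R=\partial_t\tilde v+(\tilde v\cdot\nabla)\tilde v+\nabla\tilde p+ge_2.
\]
After decreasing $t_*(n)$, the fields $\tilde v$ and $P$ are bounded in $C^2$, $P$ is positive in $\Omega^a_t$ and negative above $S^a_t$, and $|P|\ge c_1\min\{1,\dist(\cdot,S_t^a)\}$. These bounds can be taken independent of $n$, because the approximate solution converges to the wave as $t\to-\infty$.

Now $R=O(e^{n\sigma t})$ in $\Omega_t^a$, and $(\partial_t+\tilde v\cdot\nabla)P=O(e^{n\sigma t})$ on $S^a_t$. Both expressions are bounded and Lipschitz. If $\chi^a$ is the indicator function of $\Omega^a_t$, it follows that
\begin{equation}\label{eq:residual}
|R|^2\le K(1-\chi^a)|P|+C_ne^{n\sigma t},\qquad|(\partial_t+\tilde v\cdot\nabla)P|\le K|P|+C_ne^{n\sigma t},
\end{equation}
with $K$ independent of $n$.

\emph{Step 3: The relative energy.} Let $t_0=\sigma^{-1}\ln\epsilon$, and take $\Omega^a_{t_0}$ and $\tilde v(t_0)$ as initial data at time $t_0$. They are $O(\epsilon)$-close to the wave in every $C^j$. Let $(\Omega_t,v)$ be a classical solution with these data, and let $\chi$ be the indicator function of $\Omega_t$. If $f\ne0$, we take $r\le r_0$ and may assume that (ii) fails, so that the free surface never meets the support of $f$. Define
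\[
E=\frac12\int\chi|v-\tilde v|^2+\int(\chi^a-\chi)P=\frac12\int\chi|v-\tilde v|^2+\int|\chi^a-\chi||P|.
\]
The field $v-\tilde v$ is divergence free and tangent to the bed. It is therefore orthogonal in $L^2(\Omega_t)$ to $\nabla f$ and to the gradient of the pressure. The transport theorem gives
\begin{align*}
\frac d{dt}\frac12\int\chi|v-\tilde v|^2&=\int\chi(v-\tilde v)\cdot\bigl(\nabla P-R-((v-\tilde v)\cdot\nabla)\tilde v\bigr),\\
\frac d{dt}\int\chi P&=\int\chi(\partial_t+v\cdot\nabla)P,\\
\frac d{dt}\int\chi^aP&=\int\chi^a(\partial_t+\tilde v\cdot\nabla)P.
\end{align*}
In the last line we used that $P=0$ on $S^a_t$. The terms $(v-\tilde v)\cdot\nabla P$ cancel, and so
\[
E'=-\int\chi(v-\tilde v)\cdot\bigl(R+((v-\tilde v)\cdot\nabla)\tilde v\bigr)+\int(\chi^a-\chi)(\partial_t+\tilde v\cdot\nabla)P.
\]
Both domains have bounded volume. By \eqref{eq:residual} we obtain $E'\le K'E+C_ne^{n\sigma t}$, with $K'$ independent of $n$. We now fix $n\ge3$ with $n\sigma>K'$. Since $E(t_0)=0$,
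\begin{equation}\label{eq:E}
E(t)\le Ce^{3\sigma t}\qquad\text{for }t_0\le t\le t_*,
\end{equation}
with $C$ independent of $t_0$.

\emph{Step 4: Conclusion.} Choose an open set $O\Subset\Omega$ on which $u\not\equiv0$. Let $O_t$ be the set of points $(x,Z)$ with $x\in O$ such that both $(x,Z)$ and $(x,Z+\pi/\ell)$ lie in $\Omega_t$. For very negative $t$, the function $P$ is bounded below on $O\times\R$. Hence the complement of $O_t$ in $O\times\R$ has measure at most $CE(t)$ per period. By \eqref{eq:va} and \eqref{eq:E}, there is $c_2>0$ such that
\[
\|v(t,x,Z)-v(t,x,Z+\pi/\ell)\|_{L^2(O_t)}\ge c_2e^{\sigma t}-o(e^{\sigma t}),
\]
uniformly in $t_0\le t$. For every $Z$-independent $\bar v$, the left-hand side is at most $2\|v(t)-\bar v\|_{L^2(\Omega_t)}$. We fix $t=t_1\le t_*$ so negative that the right-hand side is positive. This yields (i), after shifting the initial time from $t_0$ to $0$.
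\end{proof}

The waves in Theorem \ref{thm:small} have $N>0$ and $p>0$ below the surface, since they are $C^2$-close to a hydrostatic flow. They are therefore nonlinearly unstable in the sense of (i).

\subsection{On downstream waves}
Let $\gamma$ be smooth and satisfy the hypotheses of \cite[Theorem 4.1]{WW} at a laminar flow with surface velocity $\lambda_0>0$, and suppose $\gamma\ge0$. In \cite[Section 5.3]{WW} it is shown that all waves on the resulting global continuum $\mathcal C_0$ satisfy $\psi_Y>0$ in $\overline\Omega$ and do not overhang. They are symmetric by construction, and smooth by the usual bootstrap argument. The following result covers all non-flat ones if $\gamma(0)>0$.

\begin{corollary}
Consider a non-flat symmetric wave with $\psi_Y>0$ in $\overline\Omega$. Suppose that $\gamma\ge0$ on $[-m,0]$, and that $\gamma$ does not vanish identically on any interval $(-\delta,0)$. Then for every $\ell>0$ there are infinitely many roll modes. For each of them, Theorem \ref{thm:nonlinear} holds with alternative (i).
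\end{corollary}
\begin{proof}
The surface is a graph. By Lemma \ref{lma:Lambda}(ii), $\Lambda>0$ on some streamline, so Theorem \ref{thm:weyl} applies. It remains to check the sign of the pressure, for which we recall the argument of \cite{CSV21,Spielvogel,WW}. By \eqref{eq:frame},
\[
-\Delta p=2V^{-2}\bigl(|DU|^2-\gamma\,DU\cdot\nabla\psi\bigr).
\]
Inserting $DU=-\nabla p-ge_2$, we find a bounded vector field $w$ with
\[
\Delta p+w\cdot\nabla p=-2gV^{-2}(g+\gamma\psi_Y)<0.
\]
Moreover, $p_Y=-g$ on the bed and $p=0$ on $S$. The maximum principle and Hopf's lemma give $p>0$ in $\overline\Omega\setminus S$ and $N>0$.
\end{proof}

\appendix
\section{An abstract counting lemma}\label{appx}
The following is a version of the spectral flow inequality for strongly indefinite forms.

\begin{lemma}\label{lma:count}
Let $\HH=\HH_+\oplus\HH_-$ be an orthogonal decomposition of a real Hilbert space, and let $\RR=\pm1$ on $\HH_\pm$. Let $K_\sigma$, $\sigma\in[\sigma_0,\infty]$, be a norm-continuous family of compact self-adjoint operators with $K_\infty=0$, and put $b_\sigma(u,\hat u)=((\RR+K_\sigma)u,\hat u)$. Suppose that $\NN$ is a closed subspace of finite codimension $d$ in $\HH_-$, that $\VV\subset\HH$ is finite-dimensional with $\VV\cap\NN=\{0\}$, and that $b_{\sigma_0}(u,u)<0$ for all nonzero $u\in\NN\oplus\VV$. Then
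\[
\sum_{\sigma>\sigma_0}\dim\ker(\RR+K_\sigma)\ge\dim\VV-d.
\]
\end{lemma}
\begin{proof}
The operators $K_\sigma$ form a compact set of compact operators. Hence there is a closed subspace $\NN'\subset\NN$, of finite codimension $d'$ in $\HH_-$, on which $\|K_\sigma z\|\le\frac12\|z\|$ for all $\sigma$. On the orthogonal complement $\mathcal E$ of $\NN'$ in $\HH$, define
\[
s_\sigma(v)=\max_{z\in\NN'}b_\sigma(v+z,v+z).
\]
This quadratic form is represented by the Schur complement of $\RR+K_\sigma$. The Schur complement is norm-continuous in $\sigma$, and its kernel has the same dimension as that of $\RR+K_\sigma$. It is a compact perturbation of the identity, because $\mathcal E\cap\HH_-$ is finite-dimensional. Thus $s_\sigma$ has a finite Morse index $i(\sigma)$, and $i(\infty)=d'$.

The form $s_{\sigma_0}$ is negative definite on $(\NN\oplus\VV)\cap\mathcal E$, so $i(\sigma_0)\ge\dim\VV+d'-d$. For $\sigma$ near any given $\sigma_1$ we have
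\[
i(\sigma_1)\le i(\sigma)\le i(\sigma_1)+\dim\ker(\RR+K_{\sigma_1}).
\]
If the sum in the statement is finite, it therefore bounds $i(\sigma_0)-i(\infty)$ from above. This proves the claim.
\end{proof}

\end{document}
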